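\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Spectral Curves of Non-Bipartite Dimer Networks on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kenyon, Sun, and Wilson obtained the finite-size corrections of non-bipartite periodic dimer models under a conjecture on the zeros of the characteristic polynomial on the unit torus.
We determine these zeros for every nondegenerate periodic planar graph with positive weights.
There are never more than two.
Either the model becomes bipartite when finite subgraphs are contracted, or there is at most one zero and it is a real positive node.
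This proves the conjecture, apart from an unavoidable exception for models of the first kind.
For models of the second kind the critical weights form a smooth hypersurface, along which the free energy has the logarithmic singularity of the Ising model.
\end{abstract}

\maketitle

\section{Introduction}
The dimer model on a doubly periodic planar graph is governed by the zeros of its characteristic polynomial on the unit torus.
For bipartite graphs these zeros were described by Kenyon, Okounkov, and Sheffield~\cite{KO06,KOS06}, who deduced the classification into frozen, liquid, and gaseous phases.
For non-bipartite graphs the zeros are understood for the Fisher graphs of Ising models, through work of Li~\cite{Li12,Li14} and of Cimasoni and Duminil-Copin~\cite{CD13}, and for individual lattices by direct computation~\cite{FMS02,KSW16}.
To our knowledge the general case has remained open.
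Kenyon, Sun, and Wilson~\cite{KSW16} assume a conjectural description of the zeros in their asymptotic expansion of the partition function on large tori, and Cimasoni~\cite{Cim24} does the same on Klein bottles.

Our use of edge signs resembles Machacek's treatment of directed networks on surfaces~\cite{Mac18}.
There the sign which a curve receives from its rotation number is written as a product of signs on edges, and these edge signs are determined only up to the gauge action at the vertices.
A Kasteleyn orientation is a signing of the same kind.
In Section~\ref{sec:sign} we use the gauge action to make a given real null vector of the Kasteleyn matrix nonnegative.
The signed graph then becomes a directed network carrying a nonnegative circulation, and the sign rule restricts the direction in which this circulation can rotate.
Section~\ref{sec:max} turns the restriction into a maximum principle.
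The zeros of the characteristic polynomial are classified in Sections~\ref{sec:flux} and~\ref{sec:barrier}, and Section~\ref{sec:free} draws the consequences for phase transitions.

\subsection{Kasteleyn Matrices}
Let $G=(V,E)$ be a connected plane graph without loops which is invariant under translation by $\Z^2$ and has finite quotient.
Its faces are open disks of bounded diameter.
Each edge $e$ has a weight $\nu_e>0$ and is directed from a vertex $e^-$ to a vertex $e^+$.
A face is \emph{clockwise odd} if it lies to the right of an odd number of edges.
Equivalently, its clockwise boundary walk has an odd number of forward steps.
We call $G$ a \emph{periodic network} if the weights and directions are $\Z^2$-invariant and every face is clockwise odd.
The \emph{Kasteleyn matrix} acts on functions on $V$ by
$$(Kf)(u)=\sum_{e:\,e^-=u}\nu_ef(e^+)-\sum_{e:\,e^+=u}\nu_ef(e^-).$$
A \emph{zero mode} is a solution of $Kf=0$.
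The same formula defines a skew-symmetric matrix for a finite connected plane graph.
Kasteleyn's theorem~\cite{Kas67} states that if all bounded faces of such a graph are clockwise odd, then $|\Pf K|$ is the total weight of its perfect matchings.

Fix sets $V_0$ and $E_0$ of representatives for the vertices and edges modulo $\Z^2$.
Each edge has one face on its right, so the quotient has as many edges as faces modulo $2$.
Hence $|V_0|$ is even by Euler's formula.
If $e^-\in V_0+m$ and $e^+\in V_0+n$, we write $d_e=n-m$.

A set of vertices or edges is \emph{periodic} if it is invariant under a finite index subgroup of $\Z^2$.
We call $G$ \emph{admissible} if every edge lies in a periodic perfect matching.
Corollary~\ref{cor:general} will show that this assumption excludes only models which are essentially of dimension zero or one.

\subsection{Characteristic Polynomials}
Let $\T=(\R/2\pi\Z)^2$, identified with the unit torus through $(z,w)=(e^{i\theta_1},e^{i\theta_2})$.
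A function $\psi$ has \emph{frequency} $\theta\in\T$ if $\psi(v+n)=e^{i\theta\cdot n}\psi(v)$ for all $n\in\Z^2$.
On these functions $K$ acts by a skew-Hermitian $V_0\times V_0$ matrix $K(\theta)$.
The \emph{characteristic polynomial} is
$$P(\theta)=\det K(\theta).$$
It is a Laurent polynomial in $z$ and $w$, and it is real and even on $\T$.
We call $\theta$ \emph{real} if $z,w\in\{\pm1\}$.
At these four points $K(\theta)$ is real and skew-symmetric, so $P(\theta)\ge0$.
A \emph{positive node} is a zero of $P$ on $\T$ with vanishing gradient and positive definite Hessian.

If $\Z^2$ is replaced by a finite index subgroup $\Lambda$, the characteristic polynomial becomes
\begin{equation}
P_\Lambda(\theta)=\prod_{\eta\in\Lambda^\perp}P(\theta+\eta),\qquad \theta\in\T/\Lambda^\perp,
\label{eq:cover}
\end{equation}
where $\Lambda^\perp$ is the group of frequencies which are trivial on $\Lambda$.

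Suppose $G$ is bipartite with $\Z^2$-invariant color classes.
Then $P=|Q|^2$, where $Q$ is the determinant of the block of $K(\theta)$ between the two colors.
The curve $Q=0$ is a Harnack curve~\cite{KO06,KOS06}.
Together with the description of such curves in~\cite{MR01}, this gives the following statement.

\begin{thm}[\cite{KO06,KOS06}]
For an admissible bipartite network with $\Z^2$-invariant color classes, the function $|Q|^2$ on $\T$ has either no zero, or exactly two zeros which are non-real positive nodes, or exactly one zero.
In the last case its leading Taylor term is the square of a linear form or the square of a definite quadratic form.
\label{thm:harnack}
\end{thm}

We paraphrase the conjectural condition for non-bipartite graphs as follows.

\begin{conj}[\cite{KSW16}]
The characteristic polynomial of a non-bipartite network has at most two zeros on $\T$, and they are positive nodes.
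\label{conj:nodes}
\end{conj}

Some non-bipartite graphs carry bipartite dimer models in disguise, and these must be treated separately.
A \emph{barrier} is a nonempty set $X\subseteq V$, invariant under a finite index subgroup $\Lambda$, such that modulo $\Lambda$ the number of finite components of $G-X$ of odd order equals the number of vertices of $X$.
A color class of an admissible bipartite network is a barrier.
Admissible triangulations, claw-free graphs, and cubic graphs with each vertex in a triangle have no barrier (Corollary~\ref{cor:criterion}).

\begin{thm}
Let $G$ be an admissible periodic network.
Then $P$ is nonnegative on $\T$ and has at most two zeros there.
\begin{enumerate}
\item[(a)] If $G$ has no barrier, then $P$ has at most one zero on $\T$.
Such a zero $\theta$ is a real positive node, and $\dim\ker K(\theta)=2$.
\item[(b)] If $G$ has a $\Lambda$-invariant barrier, then $P_\Lambda$ is a positive multiple of the characteristic polynomial of an admissible bipartite network with $\Lambda$-invariant color classes.
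If $P$ has two zeros on $\T$, both are positive nodes.
If it has exactly one, that zero is real and is not a positive node.
\end{enumerate}
\label{thm:main}
\end{thm}

Thus Conjecture~\ref{conj:nodes} holds in a sharper form when there is no barrier.
When there is a barrier, it fails only at the degenerate zeros which bipartite models already possess.
Section~\ref{sec:barrier} opens with an example of this failure.

Several ingredients of the proof have earlier relatives.
Integrating a current which is quadratic in a zero mode goes back to Smirnov's work on the Ising model~\cite{Smi10}.
A maximum principle for the resulting function appears in~\cite{Che24}, and the bipartite construction appears in~\cite{KLRR22}.
Bounding a kernel through the topology of supports is in the spirit of van der Holst~\cite{vdH95}.
Barriers and their contraction are standard for finite graphs~\cite{LP86}.

\section{Edge Signs and the Gauge Action}
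\label{sec:sign}

We first record the sign rule for closed curves, which is essentially due to Kasteleyn.
As in~\cite[Section 3]{Mac18}, it expresses a product of edge signs through a rotation number and a count of vertices.
Here the rotation number enters as the Euler characteristic of the enclosed disk.
A \emph{cell} is a vertex, an open edge, or a face of $G$.
For a finite union of cells, $\chi$ denotes the number of vertices and faces minus the number of edges.
For a finite connected subgraph $D$, the \emph{filling} $\hat D$ is the union of $D$ and its bounded faces.

\begin{lem}
Suppose every face of $G$ is clockwise odd.
\begin{enumerate}
\item[(a)] Let $\Omega$ be a bounded open disk which is a union of cells, and let $r$ be the number of edges outside $\Omega$ whose right face is in $\Omega$.
Then the number of vertices in $\Omega$ is congruent to $r+1$ modulo $2$.
\item[(b)] Let $D$ be a finite connected subgraph, none of whose edges has the unbounded face of $D$ on its right.
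Then $\hat D$ contains an odd number of vertices of $G$.
\end{enumerate}
\label{lem:parity}
\end{lem}
\begin{proof}
Let $n_0$, $n_1$, and $n_2$ count the vertices, edges, and faces in $\Omega$ or $\hat D$.
In both cases $n_0-n_1+n_2=1$.
The number of edges whose right face is one of the $n_2$ faces is congruent to $n_2$.
This number equals $n_1+r$ in (a) and $n_1$ in (b).
\end{proof}

Let $f\ne0$ be a real zero mode.
Its \emph{current} sends the amount
$$J(e)=\nu_ef(e^-)f(e^+)$$
from $e^-$ to $e^+$.
The net flow out of a vertex $u$ is $f(u)(Kf)(u)=0$, so $J$ is a circulation.
Since the plane is simply connected, there is a \emph{stream function} $H$ on the faces, unique up to a constant, with
$$H(\text{left face of }e)-H(\text{right face of }e)=J(e).$$

The \emph{support} $S$ of $f$ is the subgraph induced by the vertices where $f\neq0$.
Its edges are exactly those with $J(e)\ne0$.
A \emph{region} is a connected component of $\R^2\setminus S$, and $H$ is constant on each region.
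We call a region $R$ a \emph{peak} if $H$ decreases whenever we leave $R$ across an edge of $S$.
A region on which $H$ attains its maximum is a peak.

An element $\epsilon\in\{\pm1\}^V$ of the gauge group acts by reversing the edges with $\epsilon(e^-)\ne\epsilon(e^+)$ and replacing $f$ by $\epsilon f$.
A closed walk uses reversed edges an even number of times, so all faces remain clockwise odd.
The matrix $K$ becomes $\epsilon K\epsilon$, so $\epsilon f$ is again a zero mode, and $S$ and $H$ do not change.
Choose $\epsilon$ so that $\epsilon f\ge0$, and call this the \emph{positive gauge}.
The new directions need not be periodic, but they have two useful properties.
\begin{enumerate}
\item[(G1)] No edge of $S$ has a peak on its right.
\item[(G2)] If a vertex $x\notin S$ has a neighbor in $S$, then some edge is directed from $S$ to $x$ and some edge is directed from $x$ to $S$.
\end{enumerate}
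Property (G1) holds because $J>0$ on $S$, and (G2) follows from $(Kf)(x)=0$.

\section{A Maximum Principle for Stream Functions}
\label{sec:max}

Suppose for a moment that $f$ vanishes nowhere.
A peak would then be a face lying to the right of no edge, and such a face is not clockwise odd.
So $H$ has no maximum.
When $f$ has zeros a peak can exist, and we show that it forces $G$ to look locally like a graph with a barrier.

Throughout this section $G$ is admissible, $f\ne0$ is a real zero mode in the positive gauge, and $R$ is a peak.
Let $X=X(R)$ be the set of vertices in $R$ which have a neighbor in $S$.

\begin{lem}
Let $C$ be a simple cycle of $G$, with directions ignored, whose open interior $\Delta$ meets $R$.
Put $Y=X\cap\overline\Delta$ and $b=|X\cap C|$.
Then $\Delta$ contains at least $|Y|-2b$ components of $G-X$ of odd order.
If $C\cap R=\varnothing$, it contains at least $|Y|+1$.
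\label{lem:count}
\end{lem}
\begin{proof}
The components of $W=R\cap\Delta$ are faces of the finite plane graph $C\cup(S\cap\overline\Delta)$.
Let $h$ be their total number of holes, so that $\chi(W)\ge1-h$.
Each hole is the filling $\hat D$ of a component $D$ of $S$ which lies in $\Delta$ and is surrounded by $R$.
These fillings are disjoint from $R$ and from each other.
By (G1) and Lemma~\ref{lem:parity}(b), each contains an odd number of vertices.
Every edge leaving $\hat D$ ends in $X$.
So the holes give $h$ odd components of $G-X$.

For each $x\in X\cap\Delta$ use (G2) to choose a directed path of two edges from $S$ through $x$ to $S$.
Let $\gamma_x$ be this path without its endpoints.
The $\gamma_x$ are disjoint open arcs in $W$, each with $\chi=-1$.
Removing them leaves an open set $W'$ with
$$\chi(W')\ge1-h+|Y|-b.$$
A component of $W'$ has $\chi\le1$, with equality only for a disk.
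Hence at least $1-h+|Y|-b$ components of $W'$ are disks.

Let $a$ be the number of components of $C\cap R$.
Unless $C\subset R$, each is an open arc with both ends in $S$.
Such an arc contains a vertex of $X$, because $S$ is an induced subgraph.
Thus $a\le b+1$.
No edge of $S$ and no arc $\gamma_x$ ends on $C\cap R$, so each component of $C\cap R$ borders only one component of $W'$.
We discard these components of $W'$.

Let $\Omega$ be a remaining disk.
Its boundary lies in $S$ and the arcs $\gamma_x$.
No edge of $S$ has $\Omega$ on its right, and the two edges of an arc $\gamma_x$ have the same component of $W'$ on their right.
By Lemma~\ref{lem:parity}(a), $\Omega$ contains an odd number of vertices.
These vertices are not in $X$, so they have no neighbors in $S$, and all their neighbors outside $\Omega$ are in $X$.
Therefore $\Omega$ contains an odd component of $G-X$.

In total we have found at least $|Y|-b+1-a\ge|Y|-2b$ odd components.
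If $C\cap R=\varnothing$, then $a=b=0$.
\end{proof}

By admissibility there is a finite family $M_1,\dots,M_s$ of periodic perfect matchings which covers $E$ and is closed under translation.
Call a finite connected set of vertices \emph{tight} if exactly one edge of each $M_i$ leaves it.
A tight set has odd order, and at most $s$ edges leave it.

Tight sets have at most $L$ vertices for a constant $L$.
Indeed, every vertex lies on two infinite periodic walks which stay within a bounded distance of the horizontal and of the vertical line through it.
A sufficiently large finite connected set has large height or width, so it meets more than $s$ disjoint walks of this kind, and each of them must leave it.

Call $x\in X$ \emph{regular} if all its neighbors lie in tight components of $G-X$.

\begin{thm}
Every peak $R$ is unbounded.
Moreover, for every $\rho\geq 1$ there is a vertex $x_0\in X(R)$ such that all vertices of $X(R)$ within graph distance $\rho$ of $x_0$ are regular.
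Every component of $S$ which comes within distance $\rho$ of $x_0$ has at most $L$ vertices.
\label{thm:max}
\end{thm}
\begin{proof}
Since faces have bounded diameter, there are disjoint nested simple cycles $C_1,C_2,\dots$ whose interiors $\Delta_k$ exhaust the plane and have diameter $O(k)$.
If $R$ were bounded, Lemma~\ref{lem:count} applied to a large $C_k$ would give $|X|+1$ finite odd components of $G-X$.
This is impossible since $G$ has a perfect matching.
If $X$ were empty, then by connectivity $R$ would contain no vertex, hence no edge, and would be a single face.
So $R$ is unbounded and $X\ne\varnothing$.

The numbers $y_k=|X\cap\overline{\Delta}_k|$ are nondecreasing, eventually positive, and $O(k^2)$.
Hence for every $\delta>0$ there are arbitrarily large $k$ with $y_{k+\rho}\le(1+\delta)y_k$.
Apply Lemma~\ref{lem:count} to $C_{k+\rho}$, for which $b\le\delta y_k$.
We obtain at least $|Y|-2b$ odd components with all their neighbors in $Y$.

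Each $M_i$ joins each of these components to $Y$ at least once, so it joins at most $2b$ of them more than once.
Thus at least $|Y|-2(s+1)b$ of the components are tight.
Each $M_i$ therefore matches all but at most $2(s+1)b$ vertices of $Y$ into tight components.
As the $M_i$ cover $E$, at most $2s(s+1)\delta y_k$ vertices of $Y$ fail to be regular.

Balls of radius $\rho$ have bounded size.
So for small $\delta$ some $x_0\in X\cap\overline\Delta_k$ has distance greater than $\rho$ from all these vertices.
The ball of radius $\rho$ about $x_0$ lies in $\overline\Delta_{k+\rho}$, so all its vertices in $X$ are regular.
By induction on the distance from $x_0$, every vertex of the ball lies in $X$ or in a tight component of $G-X$.
The last assertion follows because $S$ is disjoint from $X$.
\end{proof}

\section{The Flux of a Zero Mode}
\label{sec:flux}

For a zero mode $\psi$ of frequency $\theta$ define its \emph{flux} by
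$$\Phi(\psi)=\sum_{e\in E_0}\nu_e\re\bigl(\overline{\psi(e^-)}\,\psi(e^+)\bigr)\,d_e\in\R^2.$$
Let $A(\theta)=-iK(\theta)$, a Hermitian matrix.
Differentiating its entries in a direction $\xi\in\R^2$ gives
\begin{equation}
\psi^*\,\partial_\xi A(\theta)\,\psi=2\,\xi\cdot\Phi(\psi),
\label{eq:velocity}
\end{equation}
where $\psi$ is identified with its restriction to $V_0$.

Let $\K$ be the real vector space of all real functions which are finite sums $f=\sum_\theta\psi_\theta$ of zero modes with distinct frequencies.
Its dimension, which could a priori be infinite, is $\sum_{\theta\in\T}\dim\ker K(\theta)$.
Setting $\Phi(f)=\sum_\theta\Phi(\psi_\theta)$ defines a quadratic map $\K\to\R^2$.
If $J_0$ is the average of the current of $f$ over all translations, then $\Phi(f)=\sum_{e\in E_0}J_0(e)d_e$.
This is the homology class of $J_0$ on the torus $\R^2/\Z^2$.

\begin{thm}
If $G$ is admissible and has no barrier, then $\Phi(f)\ne0$ for every nonzero $f\in\K$.
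\label{thm:flux}
\end{thm}
\begin{proof}
Suppose $f=\sum_\theta\psi_\theta$ is nonzero and $\Phi(f)=0$.
We will construct a barrier.

We first show that the stream function is a finite sum of functions with frequencies.
Write $J=\sum_\alpha J_\alpha$, where $J_\alpha$ has frequency $\alpha$ and each $\alpha$ is a sum of two frequencies of $f$.
Each $J_\alpha$ is a complex circulation and has a stream function $H_\alpha$.
The difference $c_n=H_\alpha(\,\cdot+n)-e^{i\alpha\cdot n}H_\alpha$ is constant, and
$$c_n+e^{i\alpha\cdot n}c_m=c_{n+m}=c_m+e^{i\alpha\cdot m}c_n.$$
For $\alpha\ne0$ choose $m$ with $e^{i\alpha\cdot m}\ne1$, and add a constant to $H_\alpha$ so that $c_m=0$.
Then all $c_n$ vanish, so $H_\alpha$ has frequency $\alpha$.
For $\alpha=0$ the circulation $J_0$ is a boundary on the torus because $\Phi(f)=0$, so $H_0$ is $\Z^2$-invariant.

Let $\iota(n)=(e^{i\theta\cdot n})_\theta$, with $\theta$ running over the frequencies of $f$.
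The closure $\Gamma$ of $\iota(\Z^2)$ is a compact abelian Lie group.
For $\tau\in\Gamma$ the function $f_\tau=\sum_\theta\tau_\theta\psi_\theta$ is a nonzero real zero mode, and $f_\tau(v+n)=f_{\tau\iota(n)}(v)$.
Each character $n\mapsto e^{i\alpha\cdot n}$ above extends to a continuous character $\tau\mapsto\tau_\alpha$ of $\Gamma$.
By continuity $H^\tau=\sum_\alpha\tau_\alpha H_\alpha$ is a stream function of $f_\tau$, which we may take to be real, and $H^\tau(F+n)=H^{\tau\iota(n)}(F)$.
Since $\Gamma$ is compact and there are finitely many orbits of faces, $H^\tau(F)$ attains a maximum over all pairs $(\tau,F)$.
For the maximizing $\tau$ the zero mode $f_\tau$ has a peak.

For a connected set $U$ of $L+1$ vertices let $p_U(\sigma)=\prod_{v\in U}f_\sigma(v)$.
Theorem~\ref{thm:max} gives arbitrarily large balls such that $p_U(\tau)=0$ whenever $U$ lies in one of them.
Translate their centers into $V_0$ and pass to a convergent subsequence in $\Gamma$.
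We obtain $\sigma\in\Gamma$ with $p_U(\sigma)=0$ for all $U$.
Since $p_U(\sigma\iota(n))=p_{U+n}(\sigma)$ and $\sigma\iota(\Z^2)$ is dense, every $p_U$ vanishes identically on $\Gamma$.

Let $\Gamma_0$ be the identity component of $\Gamma$.
The subgroup $\Lambda=\iota^{-1}(\Gamma_0)$ has finite index in $\Z^2$.
The countably many functions $\tau\mapsto f_\tau(v)$ are real analytic on $\Gamma_0$.
Choose a new $\tau\in\Gamma_0$ at which only the identically zero ones vanish, and put $g=f_\tau$.
The support of $g$ is $\Lambda$-invariant, and its components have at most $L$ vertices.
So $g$ has exactly one unbounded region $R$, namely the complement of the fillings of these components.

We claim that $R$ is a peak of $g$.
Otherwise some component $D$ of the support borders $R$, and the stream function of $g$ is larger somewhere in $\hat D$ than on $R$.
Its maximum over $\hat D$ is then attained on a bounded peak, contrary to Theorem~\ref{thm:max}.

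The set $X=X(R)$ and its subset of regular vertices are $\Lambda$-invariant.
Theorem~\ref{thm:max} with large $\rho$ shows that $X$ is nonempty and that all its vertices are regular.
By connectivity every component of $G-X$ is tight.
The periodic matching $M_1$ gives a bijection between $X$ and these components, so $X$ is a barrier.
\end{proof}

The next lemma says that the fluxes cannot all point to one side.

\begin{lem}
If $P$ has a zero on $\T$, then there are nonzero zero modes $\psi_1,\dots,\psi_r$ with $r\ge1$, each having a frequency, such that $\sum_j\Phi(\psi_j)=0$.
\label{lem:balance}
\end{lem}
\begin{proof}
The fluxes of the unit vectors in the spaces $\ker K(\theta)$, for $\theta\in\T$, form a nonempty compact set.
If the lemma fails, its convex hull avoids the origin.
Then some $\xi$ has positive inner product with all these fluxes, and by compactness we may take $\xi\in\Z^2$.
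Let $P(\theta_0)=0$ and consider the $2\pi$-periodic family $A(\theta_0+t\xi)$.
By~\eqref{eq:velocity}, its derivative is positive definite on its kernel for every $t$.
First order perturbation theory shows that every eigenvalue which reaches zero passes from negative to positive.
So the number of negative eigenvalues never increases, and it drops at $t=0$.
This contradicts periodicity.
\end{proof}

We also need the theorem of Finsler and Calabi~\cite{Cal64}.
It states that if two real quadratic forms on $\R^n$ with $n\ge3$ have no common nonzero root, then some linear combination of them is positive definite.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Suppose $P$ has a zero, and take $\psi_1,\dots,\psi_r$ from Lemma~\ref{lem:balance}.
We have $\Phi(\psi_j)=\Phi(\re\psi_j)+\Phi(\im\psi_j)$.
So there is a nonempty finite list of nonzero $f_j\in\K$ with
\begin{equation}
\sum_j\Phi(f_j)=0.
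\label{eq:sum}
\end{equation}
If $\dim\K\ge3$, choose a finite dimensional subspace of dimension at least three which contains the $f_j$.
By Theorem~\ref{thm:flux} and the theorem of Finsler and Calabi, some $\xi\cdot\Phi$ is positive definite on it.
This contradicts~\eqref{eq:sum}.
Hence $\dim\K\le2$.

Suppose $P$ vanishes at a non-real $\theta$.
Then the only zero modes with a frequency are the multiples of one $\psi$ and of $\overline\psi$.
Since $\Phi(\overline\psi)=\Phi(\psi)$, Lemma~\ref{lem:balance} forces $\Phi(\psi)=0$.
Then $\Phi(\re\psi)=\Phi(\psi)/2=0$, contrary to Theorem~\ref{thm:flux}.
So every zero is real.
A real skew-symmetric matrix of even order has a kernel of even dimension.
Therefore $P$ has exactly one zero $\theta$, and $\K$ is the two dimensional real kernel of $K(\theta)$.

We claim that for $\xi\ne0$ the form $\xi\cdot\Phi$ on $\K$ is not semidefinite.
If it were, then by~\eqref{eq:sum} all $f_j$ would lie in its null space.
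On that space $\Phi$ takes values in the line $\xi^\perp$, so it is a single real quadratic form.
This form has no nonzero root by Theorem~\ref{thm:flux}, so it is definite, which again contradicts~\eqref{eq:sum}.
Thus $\det(\xi\cdot\Phi)<0$ for all $\xi\ne0$, where the determinant is taken in an orthonormal basis of $\K$.

Let $K_1$ be the restriction of $K(\theta)$ to the orthogonal complement of $\K$, so that $\det K_1>0$.
As $\theta$ is real, $\partial_\xi A(\theta)$ is real and symmetric, and by~\eqref{eq:velocity} its compression to $\K$ is $2\,\xi\cdot\Phi$.
Taking a Schur complement gives
$$P(\theta+\xi)=\det K_1\cdot\det(2i\,\xi\cdot\Phi)+O(|\xi|^3)=-4\det K_1\cdot\det(\xi\cdot\Phi)+O(|\xi|^3).$$
Hence $\theta$ is a positive node.
\end{proof}

\section{Contracting a Barrier}
\label{sec:barrier}

We begin with an example.
Give the three edge directions of the hexagonal lattice weights $a$, $b$, and $c$, and replace each white vertex by a triangle with edges of weight one.
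The resulting graph is admissible and not bipartite, and the black vertices form a barrier.
The contraction below shows that, up to the signs of $z$ and $w$, its characteristic polynomial is a positive multiple of $|a+bz+cw|^2$.
For $a=b=c$ there are two non-real positive nodes.
For $a=b+c$ there is a single zero with degenerate Hessian.
So Conjecture~\ref{conj:nodes} does need the exception in Theorem~\ref{thm:main}(b).

\begin{lem}
Let $X$ be a $\Lambda$-invariant barrier in an admissible network $G$.
Then $X$ is independent and all components of $G-X$ are finite.
Contracting them gives a bipartite plane graph $G'$.
With suitable weights and directions $G'$ is an admissible $\Lambda$-periodic network, and $P_\Lambda$ is a positive multiple of its characteristic polynomial.
\label{lem:contract}
\end{lem}
\begin{proof}
A periodic perfect matching joins each finite odd component of $G-X$ to $X$.
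Counting modulo a common period shows that it does so exactly once, and that this uses every vertex of $X$.
By admissibility every edge at $X$ leads to a finite odd component.
By connectivity there are no other components.

Let $D$ be a component, and call $v\in D$ a \emph{port} if it has a neighbor in $X$.
For each port $v$ the graph $D-v$ has a perfect matching.
We claim that the set $U$ of vertices in $\hat D\setminus D$ is empty.
The unique edge of a periodic perfect matching which leaves $D$ ends in $U$ exactly when $|U|$ is odd.
If $U$ were nonempty, there would be edges from $D$ both to $U$ and to the outside of $\hat D$, and those of one kind would lie in no periodic perfect matching.
This proves the claim, so the bounded faces of $D$ are faces of $G$.

The Kasteleyn matrix $K_D$ has odd order, so it has a null vector $g_D$ with entries $\pm\Pf K_{D-v}$.
These entries are nonzero at the ports, by Kasteleyn's theorem applied to $D$ with a pendant edge at $v$.
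Choose the $g_D$ compatibly with $\Lambda$, and apply a $\Lambda$-invariant gauge transformation to make them nonnegative.
This does not change $P_\Lambda$.
Form $G'$ by contracting each $\hat D$ to a point.
An edge $e$ between $X$ and a port $v$ of $D$ keeps its direction and receives the weight $\nu_eg_D(v)>0$.
Periodic perfect matchings of $G$ descend to $G'$ and cover its edges.

We check that the faces of $G'$ are clockwise odd.
Under the contraction, the clockwise boundary walk of a face $F$ loses some subwalks $\pi$, each running along a component $D$ from a port $v$ to a port $v'$.
It suffices to show that $\pi$ has an even number of forward steps.
Add to $D$ a new vertex $x$ with an edge from $v'$ to $x$ of weight $g_D(v)$ and an edge from $x$ to $v$ of weight $g_D(v')$.
Draw them in $F$, so that together with $\pi$ they bound a new face.
The new graph has a perfect matching, yet $g_D$ extended by zero is a null vector of its Kasteleyn matrix.
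By Kasteleyn's theorem the new face is not clockwise odd.
The two new edges are both forward steps, so $\pi$ has an even number of forward steps.

It remains to compare determinants.
Choose representatives modulo $\Lambda$ which keep each component whole, and choose a port $v_D$ of each component.
Use the basis consisting of the vectors $g_D$, the unit vectors of the sets $D-v_D$, and the unit vectors of $X$.
The Kasteleyn matrix for $\Lambda$ is then congruent, through a constant real matrix, to
$$\begin{bmatrix}0&0&-B^*\\0&K_2&-C^*\\B&C&0\end{bmatrix}.$$
Here $K_2=\bigoplus_DK_{D-v_D}$ is constant with positive determinant, and $B=B(\theta)$ is the square block between the two colors of $G'$.
The determinant of this matrix is $\det K_2\cdot|\det B|^2$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Suppose $G$ has a $\Lambda$-invariant barrier.
By Lemma~\ref{lem:contract} and Theorem~\ref{thm:harnack}, $P_\Lambda$ has finitely many zeros on $\T/\Lambda^\perp$, and their orders add up to at most four.
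By~\eqref{eq:cover} the same holds for $P$ on $\T$.
An isolated zero of a real analytic function of two variables has even order, so $P$ has at most two zeros.

If there are two, both have order two.
Their quadratic terms divide a definite quadratic form or its square, so they are definite.
If there is exactly one, it is real since $P$ is even.
It then has the same leading term as the only zero of $P_\Lambda$, up to a constant, so it is not a positive node.

In both (a) and (b) the complement of the zeros in $\T$ is connected and contains a real point.
Hence $P$ is positive on this complement, and the definite quadratic terms above are positive definite.
\end{proof}

The absence of a barrier can often be seen locally.

\begin{cor}
Let $G$ be admissible.
If the neighbors of each vertex induce a subgraph with at most two components, then $G$ has no barrier, and Theorem~\ref{thm:main}(a) applies for all positive weights.
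\label{cor:criterion}
\end{cor}
\begin{proof}
A barrier $X$ is independent, so each of its vertices has at most two distinct neighbors in $G'$.
After parallel edges of $G'$ are merged, the connected graph $G'/\Lambda$ has no more edges than vertices.
Its fundamental group is then cyclic, so it has no connected cover with group $\Lambda\cong\Z^2$.
This is a contradiction.
\end{proof}

We can also remove the assumption of admissibility.

\begin{cor}
Let $G$ be any periodic network for which the Newton polygon of $P$ has nonempty interior.
Then $P$ is a positive multiple of the characteristic polynomial of an admissible network.
In particular $P$ is nonnegative on $\T$ and has at most two zeros there.
\label{cor:general}
\end{cor}
\begin{proof}
Expand $\det K(\theta)$ over covers of the quotient graph by disjoint cycles.
Covers containing a contractible odd cycle cancel in pairs under reversal of such a cycle.
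Every other cover lifts to a periodic cover of $G$ by doubled edges, even cycles, and infinite paths, and each of its edges lies in a periodic perfect matching.
So $G$ has such a matching, and we may delete all edges lying in none without changing $P$.

Disjoint closed curves on a torus have parallel homology classes.
As the Newton polygon does not lie in a line, one component of the remaining quotient carries two independent classes.
By planarity its lift $G_1$ is connected, and all other components in the plane are finite.
They have perfect matchings, hence even order, and together they contribute a positive constant factor to $P$.
By Lemma~\ref{lem:parity}(a) the faces of $G_1$ are clockwise odd, so $G_1$ is an admissible periodic network.
\end{proof}

\section{The Free Energy and Universality of Transitions}
\label{sec:free}

Admissibility and barriers do not depend on the weights, so we now let $\nu\in\R_{>0}^{E_0}$ vary.
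Call $\nu$ \emph{critical} if $P$ has a zero on $\T$.
The \emph{free energy} and the \emph{inverse Kasteleyn matrix} are
$$\mathsf F(\nu)=\frac1{8\pi^2}\int_\T\log P(\theta)\,d\theta,\qquad K^{-1}_n=\frac1{4\pi^2}\int_\T e^{i\theta\cdot n}K(\theta)^{-1}\,d\theta\quad(n\in\Z^2).$$
A bipartite network is critical on an open set of weights, its liquid phase.
The next theorem shows that without a barrier there is no such phase, and that every singularity of $\mathsf F$ has the form found by Onsager for the Ising model.

\begin{thm}
Let $G$ be admissible with no barrier.
For real $\theta$ put $m_\theta(\nu)=\Pf K(\theta)$.
\begin{enumerate}
\item[(a)] The critical weights are the disjoint union of the four sets $\{m_\theta=0\}$, and the gradient of $m_\theta$ is nonzero on $\{m_\theta=0\}$.
\item[(b)] The free energy is analytic at noncritical weights.
Near a point of $\{m_\theta=0\}$ we have
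$$\mathsf F=\mathsf F_0-\mathsf F_1\,m_\theta^2\log m_\theta^2$$
with $\mathsf F_0$ and $\mathsf F_1$ analytic and $\mathsf F_1>0$.
\item[(c)] The matrix $K^{-1}_n$ decays exponentially in $|n|$ at noncritical weights, and it is $O(1/|n|)$ at critical weights.
\end{enumerate}
\label{thm:free}
\end{thm}
\begin{proof}
The first assertion of (a) follows from Theorem~\ref{thm:main}(a).
Suppose $m_\theta=0$, and let $f,g$ be a basis of $\K$.
Up to a nonzero factor independent of $e$, the derivative $\partial m_\theta/\partial\nu_e$ equals $f(e^-)g(e^+)-g(e^-)f(e^+)$.
Assume all these numbers vanish.
Consider the subgraph of the quotient induced by the vertices where $(f,g)\ne(0,0)$.
On each component $T$ the vector $(f,g)$ is parallel to a fixed unit vector $u_T$.
So the current of $af+bg$ is $\sum_T((a,b)\cdot u_T)^2J_T$, where $J_T$ is a fixed circulation on $T$.
Circulations with disjoint supports on a torus have parallel homology classes.
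Hence $\Phi$ takes values in a line, which contradicts the inequality $\det(\xi\cdot\Phi)<0$ from Section~\ref{sec:flux}.
This proves (a).

At noncritical weights both integrands are analytic, which gives the first assertions of (b) and (c).
Near a critical weight write $m=m_\theta$.
The function $\xi\mapsto P(\theta+\xi)$ is even, with value $m^2$ and positive definite Hessian at $\xi=0$.
The analytic Morse lemma with parameters gives local coordinates $u$ in which $P=m^2+|u|^2$.
For small $\delta>0$ the integral over the complement of $\{|u|^2\le\delta\}$ is analytic in $\nu$.
In polar coordinates the rest of $\mathsf F$ becomes
$$\int_0^\delta a(t,\nu)\log(m^2+t)\,dt,$$
where $a$ is analytic and positive for $|t|\le\delta$.
Put $b(t,\nu)=\int_{-m^2}^ta(t',\nu)\,dt'$, so that $b/(m^2+t)$ is analytic and positive.
Integration by parts shows that the integral equals $-b(0,\nu)\log m^2$ plus an analytic function.
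This proves (b).

At a critical weight the Schur complement in Section~\ref{sec:flux} gives $K(\theta+\xi)^{-1}=O(|\xi|^{-1})$.
Hence the derivatives of order $j$ of this inverse are $O(|\xi|^{-1-j})$.
Split the integral defining $K_n^{-1}$ with a smooth cutoff at $|\xi|=1/|n|$.
The inner part is $O(1/|n|)$ directly, and the outer part is $O(1/|n|)$ after two integrations by parts.
\end{proof}

\begin{rem}
For an admissible network with no barrier, Theorem~\ref{thm:main}(a) supplies the hypothesis on zeros assumed in~\cite{KSW16}.
The expansion given there therefore holds unconditionally, and only two of its cases occur: no zero, or the single real node of the critical Ising model.
\end{rem}

\end{document}
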